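\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\p}{\partial}
\newcommand{\U}{\mathbf U}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}

\title{Steady Prandtl Layers on a Finite Body with a Moving Surface:\\ From the Leading Edge to the Far Wake}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct steady Navier-Stokes flows past a finite body in the whole plane at all sufficiently large Reynolds numbers, and prove that they are described by the potential flow, a Prandtl layer and its wake. The body is any symmetric profile with smoothly cusped ends, of arbitrary thickness, and the finite flat plate is included. The fluid adheres to the surface, which slides along itself with a positive speed. We assume that the Prandtl layer stays attached, and that the velocity mismatch is small at one point, the leading edge. There is no forcing and no inflow boundary. We also determine the drag to leading order. The proof combines nonlinear positivity and energy estimates with compactness and degree theory.
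\end{abstract}

\section{Introduction}

We study the steady flow of a viscous incompressible fluid past a finite body $\mathcal B$ in the plane:
\begin{equation}\label{NS}
\U\cdot\nabla\U+\nabla P^{NS}=\nu\Delta\U,\qquad \dv\U=0\qquad\text{in }\Omega=\mathbb R^2\setminus\mathcal B .
\end{equation}
The body is $\mathcal B=\{0\le X\le \ell,\ |Y|\le S(X)\}$, where $S\in C^\infty(\mathbb R)$ is nonnegative and vanishes outside $[0,\ell]$. No smallness is required of $S$, and $S\equiv0$ is the flat plate. Both faces slide like a belt with speed $u_b>0$. With $\boldsymbol\tau$ the unit tangent pointing downstream, the no-slip and far-field conditions are
\begin{equation}\label{BC}
\U=u_b\boldsymbol\tau\ \text{ on }\p\mathcal B,\qquad \U\to e_1=(1,0)\ \text{ at infinity}.
\end{equation}

Prandtl's theory \cite{Pr} was designed for flows of this kind. It predicts that, as $\nu\to0$, the flow is potential outside a layer of width $\sqrt\nu$. The layer is born at the leading edge, follows the surface, and leaves the trailing edge as a wake. Our purpose is to prove this picture for the exterior problem (\ref{NS})--(\ref{BC}) itself. For small $\nu$, the existence of a solution is already part of the question.

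\subsection*{Boundary Layer Expansion}

Let $\Phi=s+it$ map $\Omega_+=\{Y>S(X)\}$ conformally onto the upper half-plane, with $\Phi(0)=0$ and $\Phi'\to1$ at infinity. Choose the unit of length so that $\Phi(\ell)=1$. The potential flow is $\U^E=\nabla s$, and the surface corresponds to $0\le s\le1$, $t=0$. We set
\[
J(s,t)=|\U^E|^{-2},\qquad u_e(s)=|\U^E|(s,0),\qquad g(s)=\tfrac12\big(u_b(s)^2-u_e(s)^2\big).
\]
The map $\Phi$ is smooth up to the boundary, with $\Phi'\ne0$, and $\Phi(Z)=Z+\text{const}+O(1/Z)$ by reflection. Hence $J$ is bounded below, and $|\nabla^j(J-1)|\lesssim(1+|s|+t)^{-2-j}$.

We write the Prandtl equation in von Mises variables \cite{OS}. Let $\xi$ be the stream function divided by $\sqrt\nu$, let $u_e\bar u$ be the speed in the layer, and let $h=\frac12u_e^2(\bar u^2-1)$ be the excess of total head. Then
\begin{equation}\label{Pr}
\begin{gathered}
h_s=\bar u\,h_{\xi\xi},\qquad \bar u=\sqrt{1+2J(s,0)h}\qquad(s>0,\ \xi>0),\\
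h(0,\xi)=0,\qquad h(s,0)=g(s)\ \ (0<s\le1),\qquad h_\xi(s,0)=0\ \ (s>1).
\end{gathered}
\end{equation}
The range $s>1$ is the wake. The boundary layer corrector $u_p$ is zero for $s\le0$, and for $s>0$ it is defined by
\begin{equation}\label{up}
u_p\Big(s,\int_0^\xi\frac{d\xi'}{\bar u(s,\xi')}\Big)=\bar u(s,\xi)-1 .
\end{equation}

\subsection*{Boundary Data}

\begin{definition}
A smooth speed $u_b>0$ on $[0,1]$ is \emph{attached} if (\ref{Pr}) has a solution, in the sense of Section \ref{sec.prof}, with $\inf\bar u>0$. It is \emph{matched} if $u_b(0)=u_e(0)$.
\end{definition}

By the maximum principle (Lemma \ref{L.Pr}), $u_b$ is attached whenever
\begin{equation}\label{suff}
\min_{0\le s\le1}(u_b^2-u_e^2)>-\inf_{s\ge0}u_e^2 .
\end{equation}
This holds for every $u_b>0$ on the flat plate, and for every $u_b\ge u_e$ on any body.

\subsection*{Main Result}

\begin{theorem}\label{main}
Let $u_b^0$ be attached and matched. There exist $\delta_0,\nu_0>0$ such that every smooth $u_b$ with $\|u_b-u_b^0\|_{C^5}\le\delta_0$ is attached and has the following properties.

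For each $0<\nu\le\nu_0$, problem (\ref{NS})--(\ref{BC}) has a solution $\U^\nu$ which is symmetric in $Y$, continuous up to the boundary, and smooth away from the two edges. It tends to $e_1$ uniformly at infinity, and $\nu\int_\Omega|\nabla\U^\nu|^2\le C\sqrt\nu$. For every $\rho>0$,
\begin{equation}\label{conv}
\lim_{\nu\to0}\ \sup_{\Omega_+\cap\{|(X,Y)|\ge\rho\}}\Big|\U^\nu-\Big(1+u_p\Big(s,\frac t{\sqrt\nu}\Big)\Big)\U^E\Big|=0 .
\end{equation}
If $u_b$ is matched, this also holds with $\rho=0$. The total drag on the body is
\begin{equation}\label{drag}
F^\nu=2\sqrt\nu\,\big(\mathcal C+o(1)\big),\qquad \mathcal C=-\lim_{s\to\infty}\int_0^\infty h(s,\xi)\,d\xi .
\end{equation}
\end{theorem}

Thus, for each of these bodies, the exterior problem is solvable at all large Reynolds numbers for an open set of surface speeds that does not depend on $\nu$. By (\ref{suff}), this set contains layers of arbitrarily large amplitude. However thick the body is, surface motion can suppress separation, and the inviscid limit is then d'Alembert's flow.

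\begin{corollary}[The Finite Flat Plate]\label{cor}
Let $\mathcal B=[0,1]\times\{0\}$.
\begin{itemize}
\item[(1)] The theorem applies to the constant speed $u_b=1-\delta$ when $|\delta|$ is small. The layer on the plate is self-similar, and $F^\nu=(4f''(0)+o(1))\sqrt\nu$, where $2f'''+ff''=0$, $f(0)=0$, $f'(0)=1-\delta$, $f'(\infty)=1$.
\item[(2)] It applies to every smooth $u_b>0$ with $u_b(0)=1$. If also $u_b\le1$, then
\[
0\le C_B-\lim_{\nu\to0}F^\nu/\sqrt\nu\le2\|u_b\|_{L^2(0,1)},
\]
where $C_B=1.328\ldots$ is the Blasius drag constant.
\end{itemize}
\end{corollary}

\begin{remark}[Scope]
The classical case $u_b\equiv0$ is not covered. The proof uses $u_b>0$, the small mismatch at the leading edge, the cusps, and the symmetry. We claim neither uniqueness nor a rate in (\ref{conv}).
\end{remark}

\subsection*{Existing Literature}

Guo and Nguyen \cite{GN} justified the steady Prandtl expansion over a moving plate on a short interval. Iyer treated a rotating disk \cite{I1} and non-shear outer flows \cite{I2}. In \cite{I3}, which is our starting point, he reached the whole half-line $X\ge1$ for a small constant mismatch. For a wall at rest, see G\'erard-Varet and Maekawa \cite{GM}, Guo and Iyer \cite{GI}, Gao and Zhang \cite{GZ}, and the global result near the Blasius layer of Iyer and Masmoudi \cite{IM}. Flows in a disk are studied in \cite{FGLT}, and axisymmetric pipe flows in \cite{GLMZ}. In these works the layer is either periodic or enters, already formed, through an inflow boundary. We know of no published validity theorem that includes a leading edge, a trailing edge or the wake of a finite body. The formal theory of the trailing edge and wake is due to Goldstein \cite{Go}, Stewartson \cite{St} and Messiter \cite{Me}.

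The plane exterior problem goes back to Leray \cite{Le}. It is solved at small Reynolds number \cite{FS,KR}. At large Reynolds number it is not known in general whether any solution attains the prescribed velocity at infinity. We refer to \cite{Am,Ga,Yu}, and to \cite{KZ,Zh} for the present state of the question. Fast rotation of a disk in a fluid at rest at infinity is treated in \cite{GHM}.

\subsection*{Nonlinear Estimates (Chapter II)}

The Prandtl solution is singular at both edges, and the Navier-Stokes vorticity is unbounded there. We therefore build no higher-order expansion. Instead we estimate an exact solution, assuming only that it is uniformly close to the Prandtl profile of Chapter I.

As in \cite{GN,I3}, we pair a positivity estimate with an energy estimate. The quotient multiplier is from \cite{GN}, and a weight growing like the distance from the origin is used in \cite{I3}. Here the quotient is the slope of the exact streamlines. Its equation is a viscous analogue of the flow-angle equation used for Euler flows in \cite{HN}. The trailing edge contributes a term like the $J$-integral at a crack tip \cite{Ri}, and \emph{this term has the favorable sign}. The weight removes the corresponding term at the leading edge. The energy estimate is performed on the total head, whose equation is classical \cite{GW,Am}. In these variables, the nonlinearity $vu_y$ of \cite{I3} never has to be estimated.

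\subsection*{Compactness and Degree (Chapter III)}

The estimates are sharp at every distance from the leading edge. At distances much larger than $\nu$, they give compactness in von Mises variables, and every limit solves Prandtl's equation. A related parabolic limit in stream-function coordinates appears in \cite{Zh}. At distance $O(\nu)$, the estimates give a Liouville theorem. Together these improve the closeness assumption, and degree theory then produces a solution.

\subsection*{Notation and Important Parameters}

We write $a^\perp=(a_2,-a_1)$ and $\nabla^\perp=(\p_y,-\p_x)$. The cutoff $\chi$ is smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The parameters are a tolerance $\eta$, the Reynolds number $L=1/\nu$, a truncation length $R\ge L^2$, and a weight scale $K$. First $\eta$ is chosen small. Then $L$ is taken large and $\delta_0$ small. Constants in $\lesssim$ depend only on $\mathcal B$ and $u_b^0$. Any further dependence is shown, as in $C_\eta$.

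\part*{Chapter I: Construction of Profiles}

\section{The Prandtl Layer and its Deformation}\label{sec.prof}

Let $g^0,h^0$ correspond to $u_b^0$. Fix $M$ with $|g^0(s)|\le Ms$. Fix $c_1\in(0,1)$ with $1+2J(s,0)h^0\ge c_1$ and $1+2M\sup J\le1/c_1$. Let $\mathfrak a:\mathbb R\to[a_0,a_1]\subset(0,\infty)$ be smooth, with bounded derivatives, and equal to the square root on $[c_1/4,4/c_1]$. The \emph{truncated problem} is (\ref{Pr}) with $\bar u$ replaced by $\mathfrak a(1+2J(s,0)h)$.

A \emph{solution} of either problem is a bounded function which is continuous on $\{s>0,\ \xi\ge0\}$, has $h_s,h_{\xi\xi}\in L^2_{loc}$ on that set, and takes its initial data in the sense that
\begin{equation}\label{init}
\lim_{T\to0}\frac1T\int_0^T\!\!\int|h|\sech\xi\,d\xi\,ds=0 .
\end{equation}

\begin{lemma}\label{L.Pr}
For smooth $g$, the truncated problem has a unique solution, and it is nondecreasing in $g$. The value $h(s,\xi)$ lies in the convex hull of $0$ and $g([0,\min(s,1)])$, and
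\begin{equation}\label{hdec}
|h(s,\xi)|\le C(1+s)^{-1/3}e^{-c\xi^2/s},
\end{equation}
uniformly for bounded $g$. Uniqueness also holds on finite $s$-intervals for any Lipschitz $J$, with either boundary condition alone, or with $\xi\in\mathbb R$.
\end{lemma}

\begin{proof}
Let $A(s,h)=\int_0^h dk/\mathfrak a(1+2J(s,0)k)$. Then $\p_s[A(s,h)]=h_{\xi\xi}+A_s(s,h)$, and $A_s$ is Lipschitz in $h$ on bounded sets. Take two solutions with $g_1\le g_2$, subtract, and multiply by an approximation of $1_{\{h_1>h_2\}}\sech\xi$. This gives $I'\le CI$ for $I=\int(A(s,h_1)-A(s,h_2))_+\sech\xi\,d\xi$. Comparison and uniqueness follow from (\ref{init}).

The equation is uniformly parabolic in one space variable. The classical theory \cite[Chapter VI]{LSU} solves the Dirichlet problem for $s\le1$, after cutting $g$ off near $0$ and passing to the limit. It then solves the Cauchy problem for the even extension of $h(1,\cdot)$, which is Lipschitz. Multiplying by $h_{\xi\xi}$ gives the $L^2$ bounds near $s=1$.

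The range of $h$ follows from the maximum principle. For $T\ge0$ and $0\le\sigma\le a_0/(2a_1)$, the function
\[
(s+T)^{-\sigma}\exp\big(-\xi^2/(4a_1(s+T))\big)
\]
is a supersolution of $\p_s-a\p_\xi^2$ whenever $a_0\le a\le a_1$. The choice $\sigma=T=0$ gives a Gaussian bound. The choice $T=1$, $\sigma>0$ shows that $h\to0$ as $s\to\infty$. The coefficient therefore lies in $[0.9,1.1]$ for large $s$. Restarting there with $\sigma=1/3$ and $T$ large gives (\ref{hdec}).
\end{proof}

We now deform the data. For $0\le\lambda\le4$, let $(J_\lambda,g_\lambda)$ be the piecewise linear path through
\[
(J,g),\quad(J,g^0),\quad(J,Ms),\quad(J,0),\quad(1,0)\qquad\text{at }\lambda=0,1,2,3,4,
\]
and let $h_\lambda$ solve the truncated problem. Comparison gives $h_\lambda\ge h^0$ on $[1,2]$, $h_\lambda\ge0$ on $[2,3]$, and $h_\lambda=0$ on $[3,4]$. Hence $c_1\le1+2J_\lambda h_\lambda\le1/c_1$ for $\lambda\ge1$.

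For these $\lambda$ we also have $g_\lambda(0)=0$. Lemma \ref{L.Pr} and local H\"older estimates then show that $\lambda\mapsto h_\lambda$ is continuous on $[1,4]$ in the uniform norm. The same lemma shows that $h_\lambda$ is uniformly small for small $s$ and for large $s+\xi$. We may therefore choose \emph{reference profiles} $k_\lambda\in C_c^\infty(\{s>0,\ \xi\ge0\})$ with
\begin{equation}\label{kdef}
|k_\lambda-h_\lambda|\le\eta^2\ \ (1\le\lambda\le4),\qquad k_\lambda=k_1\ \ (0\le\lambda\le1),\qquad k_4=0 .
\end{equation}
They are continuous in $\lambda$, have a common compact support, and have first derivatives bounded by $C_\eta$. We extend $h_\lambda$ and $k_\lambda$ by zero to $s\le0$.

\part*{Chapter II: a-Priori Estimates}

\section{Overview of Results}\label{sec.over}

We work in the variables $(x,y)=L(s,t)$, and we write the physical stream function as $\nu\psi$. The vorticity equation is conformally invariant. Hence (\ref{NS}) becomes
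\begin{equation}\label{sys}
q=\nabla^\perp\psi,\qquad \zeta:=\Delta\psi=J\omega,\qquad q\cdot\nabla\omega=\Delta\omega,
\end{equation}
where $\omega/\nu=\p_YU_1-\p_XU_2$. The surface is $\Gamma=(0,L)\times\{0\}$. Put
\[
r=|(x,y)|,\qquad d=\min(|x|,|x-L|)+y,\qquad \mathcal U=\{x\le r/3\}.
\]
Let $Q_\rho=(-\rho,\rho)\times(0,4\rho)$ and $\rho_j=2^{j+1}L/3$. We first solve (\ref{sys}) in $Q=Q_R$, where $R=\rho_N\ge L^2$, with
\begin{equation}\label{bc}
\psi=y\ \text{ on }\{y=0,4R\},\quad \psi_x=0\ \text{ on }\{x=\pm R\},\quad \psi_y=\beta\ \text{ on }\Gamma,\quad \omega=0\ \text{ on }\p Q\setminus\bar\Gamma .
\end{equation}
From now on $J$ denotes $1+\chi(4r/R)(J_\lambda(x/L,y/L)-1)$, $g$ denotes $g_\lambda(x/L)$, and $\beta=\sqrt{1+2Jg}$. We extend $\beta$ smoothly past the edges. Note that $|\nabla J|\lesssim L^2(L+r)^{-3}$ and $|\p_x^j\beta|\lesssim L^{-j}$ for $j\le5$. Solutions are taken in $W^{2,3}(Q)$.

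The head $H$ is defined by the first equation below, with $H(-R,0)=0$. The second equation follows from it:
\begin{equation}\label{H}
\nabla H=\omega\nabla\psi+\nabla^\perp\omega,\qquad \Delta H-q\cdot\nabla H=J\omega^2 .
\end{equation}

\begin{definition}
Let $k=k_\lambda(x/L,|\psi|/\sqrt L)$ and $\bar q=\sqrt{1+2J(x,0)k}$. A solution of (\ref{sys})--(\ref{bc}) is \emph{admissible} if
\begin{equation}\label{tube}
|q-\bar qe_1|\le\eta\ \text{ in }Q,\qquad |H-k|\le\eta\ \text{ in }\{d\ge1\}.
\end{equation}
\end{definition}

An admissible solution has $q_1\sim1$ and $\psi\sim y$. On the support of $k$ we have $C_\eta^{-1}L\le x\le C_\eta L$ and $y\le C_\eta\sqrt L$. We introduce the slope, a pressure, and a geometric term:
\[
\theta=\frac{q_2}{q_1},\qquad P=JH-\frac{|q|^2-1}2,\qquad G=-\omega\nabla J-H\nabla^\perp J .
\]
Then $|\theta|\lesssim\eta$, and $\theta=0$ on $\p Q$. From $\dv q=0$, $\Delta q=\nabla^\perp\zeta$ and $q\cdot\nabla q=\nabla|q|^2/2-\zeta\nabla\psi$, we obtain
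\begin{align}
&\mathbf f:=q\cdot\nabla q=-q_1^2\nabla^\perp\theta,\qquad q\cdot\nabla\zeta=\p_y\mathbf f_1-\p_x\mathbf f_2,\label{f}\\
&\nabla P=(\nabla\zeta+q_1^2\nabla\theta+G)^\perp,\qquad \dv(\nabla\zeta+q_1^2\nabla\theta+G)=0,\label{slope}\\
&q_1^2\Delta\theta=-q\cdot\nabla\zeta-2q_1\nabla q_1\cdot\nabla\theta.\label{laps}
\end{align}
Since $\p_xq=\mathbf f/q_1-\theta\p_yq$ and $\p_yq_1=\zeta+\p_xq_2$, we also have
\begin{equation}\label{pw}
|\nabla q|\lesssim|\omega|+|\nabla\theta|,\qquad |\nabla^2q|\lesssim|\nabla\zeta|+|\nabla\mathbf f|+|\nabla q|^2 .
\end{equation}

Our weights are $m(r)=(1+r/K)^{-3/4}$ and $\varpi(r)=(K+r)^{-1}+L(L+r)^{-2}$. Define
\begin{align*}
E&=\int_Qrm|\nabla\theta|^2+\int_{d\ge1}rm|\nabla^2q|^2,&
D&=\int_Qm|\nabla q|^2+\int_{d\ge1}m\varpi H^2,\\
\Pi&=\int_{d\ge1}\Big(rm|\nabla P|^2+\frac mrP^2\Big),&
\mathcal N&=1+m(L)\sqrt L+\int_1^L(g-k)^2(x,0)\frac{m(x)}{\sqrt x}\,dx .
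\end{align*}
Observe that $\mathcal N\lesssim\sqrt{\min(K,L)}$. The main result of this chapter is:

\begin{theorem}\label{apriori}
There is a constant $K_0$ such that, for $\eta$ small and $L\ge L_0(\eta)$, every admissible solution satisfies
\[
E+D+\Pi\le C_\eta\,\mathcal N\qquad\text{for all }K\ge K_0 .
\]
\end{theorem}

Section \ref{sec.loc} collects local estimates and embeddings. Section \ref{sec.en} proves, in order, the positivity estimate, the second-order bounds and the energy estimate.

\section{Elliptic Estimates and Embeddings}\label{sec.loc}

Besides the estimates of \cite{ADN}, we use the following case of Kondratiev's theory \cite{Ko,BR}. Consider $\Delta^2$ near a point of a straight boundary where the conditions $\phi=\phi_y=0$ change to $\phi=\Delta\phi=0$. The two lowest degrees of homogeneous $H^2$ solutions are $3/2$ and $5/2$, and the solution of degree $3/2$ is unique up to a factor. Consequently, local $W^{2,p}$ estimates hold for $2\le p<4$. Moreover, if the right-hand side is $O(d^{-5/3})$, with corresponding bounds on its derivatives, then $\phi$ is a multiple of that solution plus $O(d^{7/4})$. This expansion may be differentiated.

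\begin{lemma}[Local Estimates]\label{L.loc}
Let $\psi$ be admissible.
\begin{itemize}
\item[(a)] $|\nabla^jq|\lesssim1$ on $\{d\ge\frac14\}$ for $j\le3$. On $\{d<2\}$, $\|\nabla q\|_{L^3}\lesssim1$ and $|\nabla q|+|H|\lesssim d^{-2/3}$.
\item[(b)] Let $B\subset B'$ be the intersections of $Q$ with discs of radii $\frac18$ and $\frac14$ about a point of $\{d\ge1\}$. Then
\[
\|\nabla^3q\|_{L^2(B)}\lesssim\|\nabla^2q\|_{L^2(B')}+\|r^{-1}\nabla q\|_{L^2(B')}+L^{-2},
\]
and the last term is present only if $B'$ touches $\Gamma$.
\item[(c)] Near the trailing edge, for some constant $\kappa$ and with three derivatives,
\begin{equation}\label{tip}
\psi=\beta y+\kappa\,y\operatorname{Re}(x-L+iy)^{1/2}+O(d^{7/4}).
\end{equation}
The local norm $\mathfrak n=\|\nabla q\|_{L^3(d<2)}+\|\nabla^2q\|_{L^2(1/2<d<2)}$ at that edge satisfies
\begin{equation}\label{n}
\mathfrak n\lesssim\eta,\qquad Lm(L)\,\mathfrak n^2\lesssim E+1 .
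\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We regard $\Delta(J^{-1}\Delta\psi)=\dv(qJ^{-1}\Delta\psi)$ as a linear equation with bounded coefficients. Each pair of conditions in (\ref{bc}) is elliptic for it. The corners of $Q$ are removed by odd reflection of $\psi-y$ across the horizontal sides. Local estimates and bootstrapping give (a) away from the edges.

Near an edge, $\phi=\psi-\beta y$ satisfies the homogeneous mixed conditions. Hence
\begin{equation}\label{edge}
\|\phi\|_{W^{2,3}(d<2)}+\|\phi\|_{H^3(1/2<d<2)}\lesssim\|\nabla\phi\|_{L^2(d<3)}+L^{-1}.
\end{equation}
Estimates on discs of radius comparable to $d$ then give $|\nabla^jq|\lesssim d^{1/3-j}$ for $1\le j\le3$. Integrating (\ref{H}) gives the bound on $H$. Also $\Delta^2\phi=O(d^{-5/3})$, which yields (\ref{tip}).

For (b), note that $\Delta^2\psi=Jq\cdot\nabla\omega+2\nabla J\cdot\nabla\omega+\omega\Delta J=O(|\nabla^2q|+|\nabla q|/r)$. Subtract from $\psi$ a quadratic polynomial, chosen so that the difference is $O(\|\nabla^3\psi\|_{L^2(B')})$ in $H^3(B')$. The boundary data of the difference are polynomials, up to $O(L^{-2})$ on $\Gamma$. They are therefore controlled by this $H^3$ norm. The local $H^4$ estimate now gives (b).

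The first bound in (\ref{n}) follows from (\ref{edge}), since $|\nabla\phi|\lesssim\eta$ near the edge. For the second, put
\[
\mathfrak e=\|\nabla\theta\|_{L^2(d<5)}+\|\nabla^2q\|_{L^2(1<d<5)}+L^{-1},
\]
so that $Lm(L)\mathfrak e^2\lesssim E+1$. On the boundary of the half-annulus $\{1<d<5\}$, $\zeta$ vanishes along the axis and $q_1-\beta$ vanishes along $\Gamma$. Poincar\'e's inequality and (\ref{pw}) show in turn that $\zeta$, $\nabla q$ and $q_1-\beta$ are $O(\mathfrak e)$ in $L^2$ of this set.

To reach the inner region, let $\varphi$ be supported in $\{d<5\}$ and equal to $x-L$ on $\{d\le1\}$. Then
\[
\int(q_1-\beta)^2q\cdot\nabla\varphi=-2\int\varphi(q_1-\beta)(\mathbf f_1-q_1\beta').
\]
Since $q\cdot\nabla\varphi=q_1$ on $\{d\le1\}$, we get $\|q_1-\beta\|_{L^2(d<5)}\lesssim\mathfrak e$. Finally $\|q_2\|_{L^2(d<5)}\lesssim\mathfrak e$, because $\theta=0$ on $\{y=0\}$. Thus $\mathfrak n\lesssim\mathfrak e$ by (\ref{edge}).
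\end{proof}

\begin{lemma}[Upstream Decay]\label{L.up}
On $\mathcal U\cap\{d\ge1\}$ we have $|\omega|+|\nabla\omega|+|H|\lesssim e^{-cr}$.
\end{lemma}

\begin{proof}
Let $\varrho=r-2x$. Then $|\nabla\varrho|\le3$, $\Delta\varrho\ge0$ and $q\cdot\nabla\varrho\le-q_1/2$. So $(\Delta-q\cdot\nabla)e^{-c\varrho}\le0$ for small $c$. The vorticity is bounded on $\{\varrho=1\}$ and vanishes on $\p Q\cap\{\varrho\ge1\}$. Hence $|\omega|\lesssim e^{-c\varrho}$ on $\{\varrho\ge1\}$. On $\mathcal U$ we have $\varrho\ge r/3$. Local estimates bound $\nabla\omega$, and we bound $H$ by integrating (\ref{H}) from $(-R,0)$ within $\mathcal U$.
\end{proof}

\begin{lemma}[Embeddings]\label{L.emb}
Let $\Gamma_1=\Gamma\cap\{d\ge1\}$. For every $\sigma>0$,
\begin{align}
&\int_{d\ge1}rm|\nabla^3q|^2+\int_{\Gamma_1}m\sqrt x\,(\omega^2+|\nabla\omega|^2)\lesssim E+D+1,\label{e1}\\
&\int_{d\ge1}rm|\nabla q|^4\lesssim\eta^2E+C_\eta D,\label{e2}\\
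&\int_Qrm|G|^2\lesssim D+1,\qquad \Pi+\int_{\Gamma_1}mP^2\lesssim E+D+1,\label{e3}\\
&\int_Qm|\nabla\theta|^2+\int_{d\ge1}m|\nabla^2q|^2\le\sigma E+C_\sigma .\label{e4}
\end{align}
\end{lemma}

\begin{proof}
Sum Lemma \ref{L.loc}(b) with the weight $rm$, using (\ref{n}) near the trailing edge. This bounds $\nabla^3q$, and with it the trace of $\nabla\omega$. The trace of $\omega$ is bounded by means of
\begin{equation}\label{trace}
F(x,0)^2\lesssim\int_0^x\big(|FF_y|+F^2/x\big)\,dy .
\end{equation}
This proves (\ref{e1}).

For (\ref{e2}), cover $\{d\ge1\}$, with bounded overlap, by uniformly Lipschitz cells of diameter $l\sim\max(1,c_\eta\sqrt r)$. We have $|\nabla\bar q|\le C_\eta L^{-1/2}$, and $\bar q=1$ for $r\ge C_\eta L$. So $q$ has oscillation $O(\eta)$ on each cell, if $c_\eta$ is small. The Gagliardo-Nirenberg inequality gives
\[
\int|\nabla q|^4\lesssim\eta^2\int\big(|\nabla^2q|^2+l^{-2}|\nabla q|^2\big)
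\]
on each cell. Multiply by $rm$ and sum.

The bound on $G$ follows from $r|\nabla J|^2\lesssim\varpi$ and Lemma \ref{L.loc}(a). With (\ref{slope}), it controls $\int_{d\ge1}rm|\nabla P|^2$. To bound $P$ itself, let
\[
A_j=(Q_{\rho_{j+1}}\setminus Q_{\rho_j})\cap\{d\ge1\},\qquad 2\le\rho_j<R .
\]
After rescaling, these sets are one fixed polygon, with a small triangular notch when $j=0$. They are therefore uniformly Lipschitz. The means $P_j$ of $P$ over $A_j$ satisfy $|P_j-P_{j+1}|^2\lesssim\int_{A_j\cup A_{j+1}}|\nabla P|^2$. The numbers $\rho_jm(\rho_j)$ increase at least geometrically. The discrete Hardy inequality thus gives
\[
\int_{d\ge1}\frac mrP^2\lesssim\int_{d\ge1}rm|\nabla P|^2+Rm(R)P_{N-1}^2+1 .
\]
On $V=(-R,-R/2)\times(0,4R)$, the mean of $q_1$ equals $1$ by (\ref{bc}). There we also have $q_1=\sqrt{1-2P}+O(|\theta|+e^{-cR})$. Hence, by Poincar\'e's inequality,
\[
P_{N-1}^2\lesssim\int_{A_{N-1}}(|\nabla P|^2+|\nabla\theta|^2)+e^{-cR}.
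\]
This bounds $\Pi$, and (\ref{trace}) completes (\ref{e3}).

For (\ref{e4}), use $m\le\sigma rm$ where $r\ge1/\sigma$, and Lemma \ref{L.loc}(a) elsewhere.
\end{proof}

\section{Positivity and Energy Estimates}\label{sec.en}

\subsection{Positivity Estimate}

\begin{proposition}\label{P.pos}
$\displaystyle\int_Qrm|\nabla\theta|^2\lesssim\eta E+C_\eta(D+\mathcal N)$.
\end{proposition}

\begin{proof}
Let $w=(1-\chi(r))\,rm(r)$. For $r\ge2$ we have $0\le w'\le w/r$ and $|\Delta w|\lesssim w/r^2$. The region $r\le2$ contributes $O(1)$ to every term below. Remove from $Q$ the half-disc of radius $\varepsilon$ about the trailing edge, and multiply the second equation in (\ref{slope}) by $w\theta$. As $\varepsilon\to0$,
\begin{equation}\label{p1}
\int q_1^2\nabla\theta\cdot\nabla(w\theta)=\int w\theta\Delta\zeta-\int G\cdot\nabla(w\theta)+o(1).
\end{equation}

\emph{Step 1: The left-hand side.} Extend $\theta$ by $0$ and $q_1$ by $1$ outside $Q$, and let $\alpha$ be the polar angle. On each semicircle,
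\[
\int_0^\pi|q_1-1|\,d\alpha\lesssim\eta+C_\eta L^{-1/2}\lesssim\eta .
\]
Use the variable $d\alpha'=d\alpha/q_1^2$, whose range has length $\pi+O(\eta)$. Wirtinger's inequality and the bound $\sup\theta^2\lesssim\int\theta_{\alpha'}^2\,d\alpha'$ give
\[
\int q_1^2\theta^2\,d\alpha=\int q_1^4\theta^2\,d\alpha'\le(1+C\eta)\int\theta_{\alpha'}^2\,d\alpha'\le\frac32\int q_1^2\theta_\alpha^2\,d\alpha .
\]
Therefore
\[
\int q_1^2|\theta\theta_r|\frac wr\le\frac12\int wq_1^2\Big(\theta_r^2+\frac{\theta^2}{r^2}\Big)\le\frac34\int wq_1^2|\nabla\theta|^2 .
\]
So the left side of (\ref{p1}) is at least $\frac14\int wq_1^2|\nabla\theta|^2-C$ in the limit.

\emph{Step 2: The viscous term.} On $\p Q\setminus\bar\Gamma$ we have $\theta=\zeta=0$. On $\Gamma$ we have $\theta=0$ and $\theta_y=-\beta'/\beta$. Apply Green's formula, substitute (\ref{laps}), and integrate the transport term by parts:
\begin{equation}\label{p2}
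\begin{aligned}
\int w\theta\Delta\zeta={}&\int\zeta(2\nabla w\cdot\nabla\theta+\theta\Delta w)+\int\frac{\zeta^2}{2q_1^2}q\cdot\nabla w\\
&+\int\frac w{q_1}\big(\zeta^2\theta_y-2\zeta\nabla q_1\cdot\nabla\theta\big)-\int_\Gamma w\zeta\frac{\beta'}\beta+T_\varepsilon .
\end{aligned}
\end{equation}
Here $T_\varepsilon$ collects the terms on the small semicircle.

\emph{Step 3: The trailing edge.} Write $x-L+iy=\rho e^{i\varphi}$. By (\ref{tip}), the leading terms are
\[
\zeta\approx\kappa\rho^{-1/2}\sin\frac\varphi2,\qquad \theta\approx-\frac\kappa{2\beta}\rho^{1/2}\sin\varphi\cos\frac\varphi2 .
\]
With $w$ and $\beta$ evaluated at the edge, we find
\begin{align*}
T_\varepsilon&=w\int_0^\pi\Big(\zeta\theta_\rho-\theta\zeta_\rho+\frac{\zeta^2\cos\varphi}{2\beta}\Big)\varepsilon\,d\varphi+o(1)\\
&\longrightarrow\frac{w\kappa^2}\beta\int_0^\pi\Big(-\frac{\sin^2\varphi}4+\frac12\sin^2\frac\varphi2\cos\varphi\Big)d\varphi=-\frac{\pi w\kappa^2}{4\beta}\le0 .
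\end{align*}
This term can therefore be discarded.

\emph{Step 4: The remaining terms.} By Wirtinger's inequality and $|\nabla\theta|\lesssim|\nabla q|$, the first two integrals on the right of (\ref{p2}) are $O(D+1)$.

The third integrand is $O(w|\nabla q|^2|\nabla\theta|)$. By (\ref{e2}), its integral over $\{d\ge1\}$ is $\lesssim E^{1/2}(\eta^2E+C_\eta D)^{1/2}$. By (\ref{n}), its integral near the trailing edge is $\lesssim Lm(L)\mathfrak n^3\lesssim\eta(E+1)$.

Since $|\beta'|\lesssim1/L$, (\ref{e1}) bounds the wall term by a constant times
\[
1+(E+D+1)^{1/2}\Big(\int_0^L\frac{m\,x^{3/2}}{L^2}dx\Big)^{1/2}\lesssim1+(E+D+1)^{1/2}\mathcal N^{1/2}.
\]
Finally, the term with $G$ in (\ref{p1}) is $\lesssim(D+1)^{1/2}E^{1/2}$, by (\ref{e3}). Young's inequality completes the proof.
\end{proof}

\subsection{Second Order Bounds}

\begin{proposition}\label{P.sec}
For $\eta$ small, $E\le C_\eta(D+\mathcal N)$.
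\end{proposition}

\begin{proof}
We have $|\mathbf f|\lesssim|\nabla\theta|$ and, on $\{d\ge1\}$, $|\nabla^2\mathbf f|\lesssim|\nabla^3q|+|\nabla^2q|$. Interpolation on unit cells and (\ref{e1}) give, for any $\sigma\in(0,1)$,
\begin{equation}\label{s1}
\int_{d\ge1}rm|\nabla\mathbf f|^2\lesssim\sigma(E+D+1)+C_\sigma\int_Qrm|\nabla\theta|^2 .
\end{equation}
By (\ref{f}), $|\zeta_x|\lesssim|\nabla\mathbf f|+\eta|\nabla^2q|$.

To recover $\zeta_y$, we use Ne\v cas' inequality \cite[Chapter III]{Ga}. It states that $\|F-\bar F\|_{L^2}\lesssim\|\nabla F\|_{H^{-1}}$ on a bounded Lipschitz domain, where $\bar F$ is the mean of $F$ against a fixed bump function. After rescaling, the constant is uniform on the sets $A_j$. By (\ref{slope}),
\[
\p_x\zeta_y=\p_y\zeta_x,\qquad \p_y\zeta_y=-\p_x\zeta_x-\dv(q_1^2\nabla\theta+G).
\]
We estimate the mean of $\zeta_y$ by integrating by parts. In $L^2(A_j)$ this gives
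\[
\|\zeta_y\|\lesssim\|\zeta_x\|+\|\nabla\theta\|+\|G\|+\rho_j^{-1}\|\zeta\| .
\]
Square, multiply by $\rho_jm(\rho_j)$, and sum. By (\ref{pw}), (\ref{e2}), (\ref{e3}) and (\ref{s1}),
\[
E\lesssim(\sigma+\eta^2)E+C_\sigma\int_Qrm|\nabla\theta|^2+C_\eta(D+1).
\]
Fix $\sigma$ small, insert Proposition \ref{P.pos}, and then take $\eta$ small.
\end{proof}

\subsection{Energy Estimate}

\begin{proposition}\label{P.en}
For $K\ge K_0$ and every $\sigma>0$, we have $D\lesssim\sigma(E+D)+C_{\sigma,\eta}\,\mathcal N$.
\end{proposition}

\begin{proof}
Let $\tilde m=(1+L/(L+r))m$, so that $-\tilde m'\sim m\varpi$. Put $\mu=(1-\chi(d))\tilde m$ and $Z=H-k$. Multiplying the second equation in (\ref{H}) by $\mu Z$ gives
\begin{equation}\label{en}
\begin{aligned}
\int\mu|\nabla H|^2-\frac12\int Z^2q\cdot\nabla\mu+\frac12\int_{\p Q}\mu Z^2q\cdot n
={}&\int\mu(\nabla k\cdot\nabla H-Zq\cdot\nabla k)-\int Z\nabla\mu\cdot\nabla H\\
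&-\int\mu ZJ\omega^2+\int_{\p Q}\mu Z\p_nH .
\end{aligned}
\end{equation}

The terms containing $\nabla\mu$ contribute $O(1)$ on $\{1\le d\le2\}$. By Lemma \ref{L.up}, they also contribute $O(1)$ on $\mathcal U$, and so does the inflow integral. The outflow integral is nonnegative. Outside $\mathcal U$ we have $-q\cdot\nabla\tilde m\gtrsim m\varpi$. The left side therefore controls $\int\mu|\nabla H|^2+\int_{d\ge1}m\varpi Z^2$, up to a constant. Since $\varpi\le2/\min(K,L)$, the term $Z\nabla\mu\cdot\nabla H$ is absorbed if $K_0$ is large.

Next, $|\nabla k|\le C_\eta L^{-1/2}$. Because $q\cdot\nabla\psi=0$, we also have $|q\cdot\nabla k|\le C_\eta/L$. The support of $k$ has area at most $C_\eta L^{3/2}$. After absorption, the terms with $k$ are thus at most $C_\eta m(L)\sqrt L$. The same bound holds for $\int m\varpi k^2$.

By (\ref{H}), $\omega^2\lesssim|\nabla H|^2+|\nabla^2q|^2$. Since $|Z|\le\eta$, the term with $\omega^2$ is absorbed, up to the quantity in (\ref{e4}).

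Finally, $\p_nH=0$ on $\p Q\setminus\bar\Gamma$. On $\Gamma$ we have $\p_nH=\omega_x-\beta\omega$ and $Z=P/J+g-k$. By (\ref{e1}), the wall term is at most a constant times
\[
(E+D+1)^{1/2}\Big(\int_{\Gamma_1}\frac m{\sqrt x}P^2+\mathcal N\Big)^{1/2}.
\]
Split the last integral at $x=\sigma^{-4}$. Since $|P|\lesssim1$ on $\Gamma_1$, (\ref{e3}) shows that it is $\lesssim\sigma^2(E+D+1)+C_\sigma$. The claim now follows from (\ref{pw}) and (\ref{e4}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{apriori}]
All the quantities are finite, by Lemma \ref{L.loc}. Combine Propositions \ref{P.sec} and \ref{P.en}, with $\sigma$ small depending on $\eta$, and then use (\ref{e3}).
\end{proof}

\part*{Chapter III: Existence and Inviscid Limit}

\section{Overview of Results}

We now fix $\eta$ small, and allow constants $C$ to depend on it. The main result of this chapter is:

\begin{theorem}\label{exist}
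If $L$ is large and $\delta_0$ is small, then (\ref{sys})--(\ref{bc}) has an admissible solution for every $\lambda\in[0,4]$ and every $R=\rho_N\ge L^2$.
\end{theorem}

Step 1 identifies the limits of admissible solutions and improves (\ref{tube}). Step 2 proves Theorem \ref{exist} by degree theory. Step 3 removes the box and proves (\ref{conv}). Step 4 computes the drag.

\section{Step 1: Limits of Admissible Solutions}

Theorem \ref{apriori}, with $K\sim\rho$, and Wirtinger's inequality give, for all $\rho\ge1$,
\begin{equation}\label{scale}
\int_{r\le\rho}|\nabla q|^2+\int_{r\le\rho,\ d\ge1}\Big[r\big(|\nabla\theta|^2+|\nabla^2q|^2+|\nabla P|^2\big)+\frac{\theta^2+P^2}r+\frac{H^2}\rho\Big]\le C\sqrt{\min(\rho,L)} .
\end{equation}
Let $F$ be one of $\theta,P,\omega$. On $A_j$, both $\int|\nabla F|^2$ and the mean of $F^2$ are at most $C\rho_j^{-1/2}$. Comparing means over a chain of dyadic cells, we see that $F$ has $L^2$ norm at most $C\rho_j^{-1/4}\log\rho_j$ on each unit cell. Interpolating with Lemma \ref{L.loc}(a), and using (\ref{n}) with $K=L$, we obtain
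\begin{equation}\label{sup}
|\theta|+|P|+|\omega|+|\nabla\omega|\le Cr^{-1/10}\ \text{ on }\{d\ge1\},\qquad \mathfrak n\le CL^{-1/4}.
\end{equation}

In the next two propositions, $\psi_n$ is a sequence of admissible solutions with parameters $L_n\ge L_0$ and $R_n$. Their data $(J_\lambda,g_\lambda)$ converge in $C^1$ to $(J_*,g_*)$, and $h$ solves the truncated problem for $(J_*,g_*)$. We often omit the index $n$.

\begin{proposition}[Prandtl Scales]\label{P.far}
Let $z_n=(x_n,y_n)\in\{d\ge1\}$, with $|z_n|\to\infty$. Assume that $g_*(0)=0$, or that $|z_n|/L_n$ is bounded below. Then
\[
H_n(z_n)-h\big(x_n/L_n,\ \psi_n(z_n)/\sqrt{L_n}\big)\to0 .
\]
\end{proposition}

\begin{proof}
It suffices to argue along subsequences. If $z_n\in\mathcal U$, both terms tend to zero, by Lemma \ref{L.up} and (\ref{hdec}). Otherwise put $\rho=x_n$, so that $y_n\le3\rho\le3R$. We may assume that $\rho/L_n\to s_*\in[0,\infty]$.

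\emph{Compactness.} We use the variables $\tau=x/\rho\in(0,1]$ and $\xi=\psi/\sqrt\rho$, in which $z_n$ becomes $(1,\xi_n)$. If $\xi_n\to\infty$, we translate $\xi$ by $\xi_n$, so that it ranges over $\mathbb R$ in the limit. On compact sets of these variables, $r\sim\rho$. With $W=\sqrt\rho\,\omega$, the first equation in (\ref{H}) reads
\begin{equation}\label{vm}
H_\tau=q_1W_\xi-\theta\rho\,\omega_x,\qquad H_\xi=W-\sqrt\rho\,\omega_x/q_1,\qquad W_\xi=\rho\,\omega_y/q_1 .
\end{equation}
We have $d\tau\,d\xi=\rho^{-3/2}q_1\,dx\,dy$. So (\ref{scale}) bounds $W$ and $\rho\nabla\omega$ in $L^2(d\tau\,d\xi)$, locally on $\{d\ge1\}$.

Let $H^\flat(x,\psi)$ be the average of $H(x,\psi+\cdot)$ over $[C_0,C_0+1]$. The constant $C_0$ is chosen so that only points with $y\ge1$ occur. By (\ref{vm}), $H^\flat_\tau$ and $H^\flat_{\xi\xi}$ are bounded in $L^2_{loc}$, up to $\xi=0$ and $\tau=1$. By the parabolic Sobolev embedding, $H^\flat$ is locally equicontinuous. By (\ref{sup}), $H-H^\flat\to0$ locally uniformly on $\{d\ge1\}$. Hence a subsequence of $H$ converges locally uniformly to a bounded function $\mathcal H$, with $\mathcal H_\tau,\mathcal H_{\xi\xi}\in L^2_{loc}$.

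\emph{The limit equation.} By the definition of $P$,
\begin{equation}\label{bern}
q_1^2(1+\theta^2)=1+2JH-2P .
\end{equation}
The coefficient $J$ converges to a Lipschitz function $J_\infty(\tau)$. By (\ref{sup}), $q_1\to\sqrt{1+2J_\infty\mathcal H}$ locally uniformly. Passing to weak limits in (\ref{vm}) gives
\[
W\rightharpoonup\mathcal H_\xi,\qquad \mathcal H_\tau=\sqrt{1+2J_\infty\mathcal H}\;\mathcal H_{\xi\xi}.
\]
By (\ref{tube}), $1+2J_\infty\mathcal H$ lies in the range where $\mathfrak a$ is the square root.

\emph{The limit data.} Outside $\mathcal U$, the condition $\tau\le T$ implies $r\le3T\rho$. Thus (\ref{scale}) and Lemma \ref{L.up} give $\int_0^T\!\int\mathcal H^2\le CT^{3/2}$, which implies (\ref{init}). When $\xi_n$ is bounded, the boundary conditions also pass to the limit, since $H=g+P/J$ on $\Gamma$ and $W=0$ behind $\Gamma$.

We now apply the uniqueness in Lemma \ref{L.Pr}. Suppose that $\xi_n$ is bounded and $0<s_*<\infty$. Then $J_\infty(\tau)=J_*(s_*\tau,0)$, and so $\mathcal H(\tau,\xi)=h(s_*\tau,\sqrt{s_*}\,\xi)$. The remaining cases are $\xi_n\to\infty$, or $s_*=\infty$, or $s_*=0=g_*(0)$. In each of them the limit data vanish, so $\mathcal H=0$. In each of them the value of $h$ in the statement also tends to zero, by Lemma \ref{L.Pr}.
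\end{proof}

\begin{proposition}[Leading Edge]\label{P.le}
Let $L_n\to\infty$ and $g_*(0)=0$. Then $q_n\to e_1$ uniformly on bounded sets, and $H_n\to0$ uniformly on bounded subsets of $\{d\ge1\}$.
\end{proposition}

\begin{proof}
By Lemma \ref{L.loc}, a subsequence converges in this sense. In the limit $J$ is constant, and $v=q-e_1$ solves
\[
q\cdot\nabla v+\nabla P=\Delta v,\qquad \dv v=0\qquad\text{in }\{y>0\}.
\]
We have $v=0$ on the positive axis, and $v_2=\p_yv_1=0$ on the negative axis.

For fixed $K$, dominated convergence gives $\mathcal N\to1$. Apply Fatou's lemma in Theorem \ref{apriori}, and then let $K\to\infty$. This yields
\begin{equation}\label{fin}
\int|\nabla v|^2+\int_{d\ge1}\frac{\theta^2+P^2}r<\infty .
\end{equation}
Multiply the equation by $\chi_\rho v$, where $\chi_\rho=\chi(r/\rho)$. By Lemma \ref{L.loc}(a), the edge contributes nothing. Thus
\[
\int\chi_\rho|\nabla v|^2=\int\Big(\frac{|v|^2}2q+Pv\Big)\cdot\nabla\chi_\rho+\frac12\int|v|^2\Delta\chi_\rho .
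\]
Outside $\mathcal U$ we have $q\cdot\nabla\chi_\rho\le-c|\nabla\chi_\rho|$, so the first integrand on the right is at most $CP^2|\nabla\chi_\rho|$. In $\mathcal U$, (\ref{bern}) gives $|v|\le C(|\theta|+|P|+e^{-cr})$. Since $v$ vanishes on the positive axis, Poincar\'e's inequality bounds the last term by $C\int_{\rho<r<2\rho}|\nabla v|^2$.

By (\ref{fin}), these upper bounds tend to zero as $\rho\to\infty$. Hence $v=0$. Then $H$ is constant, and it vanishes by Lemma \ref{L.up}.
\end{proof}

\begin{corollary}\label{strict}
If $L$ is large and $\delta_0$ is small, every admissible solution satisfies (\ref{tube}) with $\eta/2$ in place of $\eta$.
\end{corollary}

\begin{proof}
Suppose not. Then there are violations at points $z_n$, with $L_n\to\infty$, $\|u_b-u_b^0\|_{C^5}\to0$ and $\lambda_n\to\lambda$. The limit data are those of $\max(\lambda,1)$, so $g_*(0)=0$. Proposition \ref{P.le} excludes bounded $z_n$.

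Let $|z_n|\to\infty$ with $d(z_n)\ge1$. Proposition \ref{P.far} and (\ref{kdef}) give $|H-k|\le\eta^2+o(1)$ at $z_n$. Then (\ref{sup}) and (\ref{bern}) give $|q-\bar qe_1|\lesssim\eta^2+o(1)$. Both are less than $\eta/2$ for small $\eta$.

In the set $\{d\le1\}$ at the trailing edge, the oscillations of $q$ and $\bar q$ tend to zero, because $\mathfrak n\to0$. So the same bound on $q$ holds there.
\end{proof}

\section{Step 2: Nonlinear Existence}

\begin{lemma}\label{triv}
For $\lambda=4$, the only admissible solution is $\psi=y$. The problem linearized at $\psi=y$ has only the zero solution.
\end{lemma}

\begin{proof}
Here $J=\beta=1$. Let $\phi=\psi-y$ and $\iota=1$, or let $\phi$ solve the linearized problem and $\iota=0$. In both cases $\zeta=\Delta\phi$ satisfies $\Delta\zeta=(e_1+\iota\nabla^\perp\phi)\cdot\nabla\zeta$.

We multiply by $(R-x)\phi$. Weighted multipliers of this type appear in \cite{I3,GZ,Zh}. Integration by parts, using (\ref{bc}), gives
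\begin{multline*}
\int(R-x)\zeta^2+\frac12\int\big(3\phi_x^2+\phi_y^2+\iota\phi_y|\nabla\phi|^2\big)+(R-1)\int_{x=-R}\phi_y^2+\int_{x=R}\phi_y^2\\
=2R\int_{x=-R}\phi\zeta_x .
\end{multline*}
Since $|\iota\phi_y|\le\eta$, every integral on the left is nonnegative.

Local boundedness on $\{x=-2\}$, the barrier $e^{cx}$, and a boundary gradient estimate give
\[
|\zeta_x|\le Ce^{-cR}\|\zeta\|_{L^2(-3<x<-1)}\qquad\text{on }\{x=-R\}.
\]
With Poincar\'e's inequality on that side, the right-hand side is absorbed for large $R$. Hence $\phi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Let $\mathcal X=W^{2,3}(Q)\cap H_0^1(Q)$. For $\phi\in\mathcal X$, let $\mathcal K\phi$ be the harmonic function which vanishes on $\{y=0,4R\}$ and satisfies $\p_x\mathcal K\phi=-\phi_x$ on $\{x=\pm R\}$. By odd reflection, $\mathcal K$ is bounded from $\mathcal X$ to $W^{2,3}$, and $\mathcal K\phi$ is smooth near $\bar\Gamma$. Put $\psi=y+\phi+\mathcal K\phi$ and $q=\nabla^\perp\psi$.

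By the Lax-Milgram lemma, there is a unique $\tilde\phi=\mathcal T_\lambda\phi\in H^2\cap H^1_0$ such that $\tilde\phi_y=\beta-1-\p_y\mathcal K\phi$ on $\Gamma$ and
\[
\int J^{-1}\Delta\tilde\phi\,\Delta\varphi=-\int J^{-1}\Delta\phi\;q\cdot\nabla\varphi
\]
for all $\varphi\in H^2\cap H_0^1$ with $\varphi_y=0$ on $\Gamma$. The natural boundary condition is $\Delta\tilde\phi=0$ off $\bar\Gamma$. So the fixed points of $\mathcal T_\lambda$ correspond exactly to the solutions of (\ref{sys})--(\ref{bc}).

On bounded sets of $\mathcal X$, $\tilde\phi$ is bounded in $W^{2,7/2}(Q)$, and in $W^{3,3}$ away from the edges. Thus $\mathcal T:[0,4]\times\mathcal X\to\mathcal X$ is continuous and compact.

Let $\mathcal S$ be the set of pairs $(\lambda,\phi)$ that give admissible solutions. On the set of all fixed points, $q$ and $H|_{\{d\ge1\}}$ depend continuously on $(\lambda,\phi)$ in the uniform norm, by elliptic regularity. So $\mathcal S$ is closed. It is bounded by Lemma \ref{L.loc}, and hence compact. By Corollary \ref{strict}, it is also relatively open among all fixed points.

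Therefore $\mathcal S$ has a bounded open neighborhood whose closure contains no other fixed points. The Leray-Schauder degree \cite{LS} of $I-\mathcal T_\lambda$ on the slices of this neighborhood does not depend on $\lambda$. By Lemma \ref{triv}, it equals $\pm1$ at $\lambda=4$. Every slice of $\mathcal S$ is thus nonempty.
\end{proof}

\section{Step 3: The Exterior Flow}

Take $\lambda=0$, fix $L$, and let $R\to\infty$. By Lemma \ref{L.loc}, a subsequence converges to a solution on the half-plane. It satisfies (\ref{tube}), (\ref{scale}), (\ref{sup}) and Lemma \ref{L.up}. By a diagonal argument, Propositions \ref{P.far} and \ref{P.le} also hold for sequences of such solutions.

Let $\U^\nu=\nabla^\perp[\nu\psi(\Phi/\nu)]$, and put $P^{NS}=H-\frac12(|\U^\nu|^2-1)$. Both $\psi$ and $\omega$ vanish on the axis outside the body. Reflection therefore gives a solution of (\ref{NS}) in $\Omega$, with $\U^\nu=u_b\boldsymbol\tau$ on $\p\mathcal B$. By conformality,
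\[
|\U^\nu-q_1\U^E|=|q_2|\,|\U^E|,\qquad \int_\Omega|\nabla\U^\nu|^2\le C\int\big(|\nabla q|^2+|\nabla J|^2\big)\le C\nu^{-1/2}.
\]
Proposition \ref{P.far}, with $L$ fixed, shows that $H\to0$ at infinity. By (\ref{sup}) and (\ref{bern}), $\U^\nu\to e_1$ uniformly at infinity.

Now let $L\to\infty$. Proposition \ref{P.far} and (\ref{tube}) give $|h_0-k_0|\le\eta$. The truncation is therefore inactive for $h=h_0$, and $u_b$ is attached. Arguing as in Corollary \ref{strict}, we obtain
\[
q-\bar u(x/L,\psi/\sqrt L)\,e_1\to0
\]
uniformly on $\{r\ge\rho L\}$ for each $\rho>0$. If $u_b$ is matched, the convergence is uniform everywhere.

Finally, $t/\sqrt\nu=\int_0^\xi d\xi'/q_1$, where $\xi=\psi/\sqrt L$. Comparing with (\ref{up}) proves (\ref{conv}) when $(s,\xi)$ stays in a compact subset of $\{s>0,\ \xi\ge0\}$. In the rest of the region considered, both $\bar u-1$ and $u_p$ are uniformly small, by Lemma \ref{L.Pr}. This proves (\ref{conv}).

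\section{Step 4: The Drag}

\emph{The tails.} Let $\Lambda\ge2$, and put $\mu=1-\chi(x/\Lambda L)\,\chi(\psi/\sqrt{\Lambda L})$. This function vanishes near $\bar\Gamma$, and $|\nabla\mu|^2+|q\cdot\nabla\mu|\le C/(\Lambda L)$. Repeat (\ref{en}) with the multiplier $\mu^2\chi_\rho^2H$. For large $\Lambda$ we have $k=0$, and hence $|H|\le\eta$, on the support of $\mu$. There is no wall term, and $\int_{d\ge1}|\nabla^2q|^2\le C$ by (\ref{scale}). Letting $\rho\to\infty$, we obtain
\begin{equation}\label{tail}
\int\mu^2\omega^2+\limsup_{\rho\to\infty}\int H^2|\nabla\chi_\rho^2|\le C+\frac C{\Lambda L}\int_{\operatorname{supp}\nabla\mu}H^2 .
\end{equation}
Divide by $\sqrt L$ and let $L\to\infty$. By Lemma \ref{L.up}, Proposition \ref{P.far} and (\ref{hdec}), the upper limit of the right side is at most
\[
\frac C\Lambda\int_0^{2\Lambda}\!\!\int_0^\infty h^2\,d\xi\,ds\le C\Lambda^{-1/6}.
\]
Since $\Lambda$ is arbitrary, the second term on the left of (\ref{tail}) is $o(\sqrt L)$.

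\emph{A formula for the drag.} By conservation of momentum, $F^\nu$ is the integral of the momentum flux against $\nabla\chi_\rho^2$. The viscous part of that integral tends to zero as $\rho\to\infty$, because the Dirichlet integral is finite. The remaining part of the flux is
\[
P^{NS}e_1+(U_1^\nu-1)\U^\nu=H\U^\nu+O\big(H^2+P^2+\theta^2+(L/r)^4\big).
\]
On the other hand, (\ref{H}) gives $\dv(\omega\nabla\psi-Hq)=J\omega^2$. Test this identity with $\chi_\rho^2$, and use (\ref{scale}) and (\ref{tail}) for the errors. The result is
\begin{equation}\label{F}
F^\nu=2\nu\Big(\int_{y>0}J\omega^2+\int_\Gamma\beta\omega+o(\sqrt L)\Big).
\end{equation}

\emph{The limit.} Use (\ref{vm}) with $\rho=L$. Let $\varphi\ge0$ be a cutoff supported in $\{s>0,\ \xi>0\}$. Then
\[
\int\varphi(W-h_\xi)^2=-\int(H-h)\,\p_\xi\big(\varphi(W-h_\xi)\big)+o(1)\longrightarrow0 .
\]
Since $W_\xi$ is locally bounded in $L^2$, this convergence extends up to $\xi=0$ and to the traces there.

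The sets $\{d\le1\}$ contribute $O(1)$ to the integrals in (\ref{F}). The region $\{x\le\varepsilon L\}$ contributes $O(1+\sqrt{\varepsilon L})$, by (\ref{scale}), (\ref{e1}) and Lemma \ref{L.up}. Large values of $s$ and $\xi$ are controlled by (\ref{tail}). Therefore
\[
\frac{F^\nu}{2\sqrt\nu}\longrightarrow\int_0^\infty\!\!\int_0^\infty\frac{Jh_\xi^2}{\bar u}\,d\xi\,ds+\int_0^1(\bar uh_\xi)(s,0)\,ds .
\]
Integrating (\ref{Pr}), with $\bar u_\xi=Jh_\xi/\bar u$, shows that this limit equals $\mathcal C$. This proves (\ref{drag}) and completes the proof of Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
For (1) take $u_b^0=1$, and for (2) take $u_b^0=u_b$. Since $J=1$, (\ref{Pr}) becomes $\bar u_s=(\bar u^2/2)_{\xi\xi}$. In the wake, $\int(1-\bar u)\,d\xi$ is conserved and $\bar u\to1$ uniformly. So whenever $1-\bar u$ has one sign,
\[
\mathcal C=\int_0^\infty(1-\bar u)(1,\xi)\,d\xi=\int_0^1h_\xi(s,0)\,ds .
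\]

For constant $u_b$, uniqueness makes the solution self-similar on $0<s\le1$. Then $h_\xi(s,0)=f''(0)/\sqrt s$, which proves (1).

For (2), let $\bar u_B$ be the Blasius solution, which has boundary value zero. The comparison argument of Lemma \ref{L.Pr}, with $A=\bar u$, gives $0\le\bar u-\bar u_B\le1$. Multiplying both equations by $\xi$ and integrating gives
\[
\int_0^\infty\xi(\bar u-\bar u_B)(1,\xi)\,d\xi=\frac12\int_0^1u_b^2\,ds .
\]
Any function with $0\le F\le1$ satisfies $(\int_0^\infty F)^2\le2\int_0^\infty\xi F$. Hence $0\le C_B/2-\mathcal C\le\|u_b\|_{L^2(0,1)}$.
\end{proof}

\end{document}
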